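\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{outline}{Outline}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Ribbon predecessors of cable knots are cables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a nontrivial knot which is ribbon concordant to a $(p,q)$-cable is itself a $(p,q)$-cable, as conjectured by Hom and Park. For closed 3-manifolds we show that the first homology carried by spherical summands persists down a ribbon homology cobordism. Both results come from applying the degree argument of Gerstenhaber and Rothaus to families of approximate representations.
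\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Agol \cite{Agol}, knots are partially ordered by ribbon concordance. For closed 3-manifolds and ribbon rational homology cobordisms the corresponding statement is due to Friedl, Misev and Zentner \cite{FMZ} in the irreducible case, to Huber \cite{Huber} in the aspherical case, and to Ghanem \cite{Ghanem} in general. One would now like to know what lies below a given knot or manifold. Most known results give upper bounds on the complexity of a predecessor \cite{Gordon, Zemke, DLVW, AR, BHS}. Here we go in the other direction: we show that certain pieces of the geometric decomposition of the larger manifold must be present in the smaller one.

For knots $J$ and $K$ in $S^3$ we write $J\leq K$ if some concordance in $S^3\times[0,1]$ from $J\times\{0\}$ to $K\times\{1\}$ has no local maxima. For coprime integers $p\geq2$ and $q$ we write $K_{p,q}$ for the $(p,q)$-cable of $K$, with winding number $p$. We allow $K$ to be the unknot, in which case $K_{p,q}$ is the torus knot $T_{p,q}$. Hom and Park made the following conjecture \cite[Conjecture~1.1]{HP}.

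\begin{conjecture}\label{conj}
If $J$ is a nontrivial knot and $J\leq K_{p,q}$, then $J$ is the $(p,q)$-cable of some knot.
\end{conjecture}

Using knot Floer homology they verified it when $J$ is a torus knot, has genus one, or is a cable of $K$. For fibered $K$ they showed that $J$ is prime. Combining this with work of Agol and Ren \cite{AR}, they obtained the conjecture for some families of companions of simplicial volume zero. Ribbon concordances of fibered cables had been studied earlier by Miyazaki \cite{Miyazaki}. Our main result needs no hypothesis on $J$ or $K$.

\begin{theorem}\label{thm:cable}
Conjecture~\ref{conj} holds. In particular, no hyperbolic knot and no composite knot is ribbon concordant to a cable knot.
\end{theorem}

By Schubert's genus formula this also settles their genus conjecture \cite[Conjecture~1.8]{HP}: either $J=T_{p,q}$, or $g(J)\geq p+g(T_{p,q})$.

The same method applies to closed, connected, oriented 3-manifolds. A smooth oriented cobordism $W$ from $Y_0$ to $Y_1$ is a \emph{ribbon $\Q$-homology cobordism} if it arises from $Y_0\times[0,1]$ by attaching handles of index $1$ and $2$, and $H_*(W,Y_0;\Q)=0$. We then write $Y_0\leq Y_1$. Let $T(Y)\subset H_1(Y;\Z)$ be the subgroup generated by the classes of the finite order elements of $\pi_1(Y)$. Equivalently, $T(Y)$ is the sum of the first homology groups of the spherical prime summands of $Y$.

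\begin{theorem}\label{thm:closed}
Let $W$ be a ribbon $\Q$-homology cobordism from $Y_0$ to $Y_1$, and let $\delta$ be the order of $H_1(W,Y_0;\Z)$. The isomorphism $H_1(Y_1;\Z[1/\delta])\to H_1(Y_0;\Z[1/\delta])$ given by $W$ maps $T(Y_1)\otimes\Z[1/\delta]$ into $T(Y_0)\otimes\Z[1/\delta]$.
\end{theorem}

\begin{corollary}\label{cor:lens}
Let $p$ be a prime and let $Z$ be any integral homology sphere. Every $Y\leq L(p,q)\#Z$ has the oriented lens space $L(p,q)$ as a connected summand.
\end{corollary}

Theorem~\ref{thm:closed} says nothing about the primes dividing $\delta$, or about summands with trivial first homology. Such summands can indeed disappear: we have $S^3\leq L(4,1)$ with $\delta=2$, and $S^3\leq P\#(-P)$ with $\delta=1$ for the Poincar\'e sphere $P$. Likewise Theorem~\ref{thm:cable} identifies the pattern but not the companion, and we cannot answer the following question.

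\begin{question}
Does $L_{p,q}\leq K_{p,q}$ imply $L\leq K$?
\end{question}

Both theorems follow from a statement about groups. Let $\Gamma$ be a group, let $F_n$ be free on $x_1,\dots,x_n$, and let $w_1,\dots,w_n\in\Gamma*F_n$. Let $E$ be the matrix whose $(i,j)$ entry is the exponent sum of $x_j$ in $w_i$. If $\delta=|\det E|$ is nonzero, we call
\[ G=(\Gamma*F_n)/\ncl{w_1,\dots,w_n} \]
a \emph{balanced extension of $\Gamma$ of determinant $\delta$}. A countable group has the \emph{Haagerup property} if it acts metrically properly by affine isometries on a Hilbert space.

\begin{theorem}\label{thm:key}
Let $\Gamma$ be a finitely generated, residually finite group with the Haagerup property and finite virtual cohomological dimension. Let $G$ be a balanced extension of $\Gamma$ of determinant $\delta$, let $m\geq1$ be coprime to $\delta$, and let $\phi\colon G\to\Z/m$ be a homomorphism. If $\phi$ vanishes on all finite order elements of $\Gamma$, then it vanishes on all finite order elements of $G$.
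\end{theorem}

For $n=1$, $\delta=1$ and $\Gamma$ torsion-free, Forester and Rourke \cite{FR} showed that $G$ is torsion-free. For $n\geq2$ new torsion can appear. Theorem~\ref{thm:key} says that abelian quotients do not see it.

The proof starts, as in the work of Gordon \cite{Gordon} and Agol \cite{Agol}, from the degree argument by which Gerstenhaber and Rothaus \cite{GR} solve the equations $w_i=1$ in a unitary group. Applying that argument to approximate representations goes back to Pestov \cite{Pestov}, see also \cite{NT}. We apply it to a family of approximate representations parametrized by a Moore space. The family detects a torsion class in $K_1(C^*_r\Gamma)$, whereas a family of unitary matrices of almost finite order is null-homotopic. Our way of extracting approximate representations from $K$-theory is due to Dadarlat and Eilers \cite{DE, Dadarlat}, and has its roots in the almost flat bundles of Connes, Gromov and Moscovici \cite{CGM}.

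\begin{remark}
As in \cite{DLVW, FMZ, HP}, a ribbon concordance or cobordism goes from the smaller object to the larger one. All we use about the concordance in Theorem~\ref{thm:cable} is that its exterior is built with handles of index $1$ and $2$. The theorem therefore also holds for strongly homotopy-ribbon concordances.
\end{remark}

\begin{outline}
Section~\ref{sec:prep} contains the facts about 3-manifolds and knots that we need. Assuming Theorem~\ref{thm:key}, we prove Theorem~\ref{thm:closed} and Corollary~\ref{cor:lens} in Section~\ref{sec:closed}, and Theorem~\ref{thm:cable} in Section~\ref{sec:cable}. Section~\ref{sec:key} proves Theorem~\ref{thm:key} and is independent of the other sections.
\end{outline}

\section{Preparations}\label{sec:prep}

Homology and cohomology have integer coefficients unless stated otherwise. The first lemma is standard, compare \cite{Gordon, DLVW}.

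\begin{lemma}\label{lem:handles}
Let $W$ be a ribbon $\Q$-homology cobordism from $Y_0$ to $Y_1$, and put $\delta=|H_1(W,Y_0)|$.
\begin{enumerate}
\item The group $\pi_1(W)$ is a balanced extension of $\pi_1(Y_0)$ of determinant $\delta$.
\item Both inclusions $Y_i\to W$ are $\Z[1/\delta]$-homology isomorphisms.
\item If $Y_0$ is a rational homology sphere, then $|H_1(Y_1)|=\delta^2\,|H_1(Y_0)|$.
\end{enumerate}
Similarly, the fundamental group of the exterior of a ribbon concordance from $J$ to $K$ is a balanced extension of the group of $J$ of determinant $1$.
\end{lemma}

\begin{proof}
The 1-handles give the generators $x_j$ and the 2-handles give the relators $w_i$. The handle chain complex of $(W,Y_0)$ has a single nonzero differential, which is given by the matrix $E$. The complex is rationally acyclic, so $E$ is square, $H_2(W,Y_0)=0$ and $|\det E|=\delta$. This gives (1), and together with Poincar\'e--Lefschetz duality it gives (2).

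In (3) we have $H_2(Y_0)=0$ and hence $H_2(W)=0$. So there are exact sequences
\begin{gather*}
0\to H_1(Y_0)\to H_1(W)\to H_1(W,Y_0)\to0,\\
0\to H_2(W,Y_1)\to H_1(Y_1)\to H_1(W)\to0.
\end{gather*}
The group $H_2(W,Y_1)\cong H^2(W,Y_0)$ has order $\delta$, and (3) follows.

The exterior of a ribbon concordance is an integral homology cobordism built on the exterior of $J$ with 1-handles and 2-handles \cite{Gordon}. The proof of (1) applies to it.
\end{proof}

\begin{lemma}\label{lem:groups}
Suppose that a finite index subgroup of $\Gamma$ is the fundamental group of a closed orientable 3-manifold $N$. Then $\Gamma$ satisfies the hypotheses of Theorem~\ref{thm:key}.
\end{lemma}

\begin{proof}
All the hypotheses pass to finite index overgroups, so let $\Gamma=\pi_1(N)$. It is residually finite by \cite{Hempel} and geometrization. It is a free product of finitely many finite groups, copies of $\Z$, and fundamental groups of closed aspherical 3-manifolds. Hence it has a torsion-free subgroup of finite index, and such a subgroup has cohomological dimension at most $3$.

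The Haagerup property holds for amenable groups, free groups and discrete groups of isometries of $\mathbb{H}^3$. It is preserved by free products, by increasing unions, and by extensions with amenable quotient \cite[Chapters~1 and~6]{CCJJV}. So we may assume that $N$ is aspherical and not hyperbolic.

After passing to a finite cover, $N$ contains a non-separating incompressible torus. Indeed, a Seifert fibered $N$ is covered by a circle bundle over a surface of positive genus. Otherwise $N$ contains an incompressible torus, which has a non-separating lift because its group is separable \cite{LN}. The infinite cyclic cover dual to the torus is an increasing union of compact irreducible 3-manifolds with nonempty incompressible toroidal boundary. These are virtually fibered, by work of Agol, Wise, Przytycki--Wise and Wang--Yu (see \cite{AFW}). So their groups are virtually free-by-cyclic, and the permanence properties above finish the proof.
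\end{proof}

Let $L$ be a nontrivial knot with group $\Gamma_L$. The \emph{outer piece} of $L$ is the JSJ piece of its exterior that contains the boundary torus. We recall the possibilities, see \cite{Budney}.
\begin{itemize}
\item The outer piece is hyperbolic.
\item The knot $L$ is composite. The outer piece is Seifert fibered and the meridian is a fiber.
\item The knot $L$ is an $(r,s)$-cable with $r\geq2$, possibly of the unknot. The outer piece is Seifert fibered and the curve of slope $rs$ is a fiber.
\end{itemize}
In the last two cases the base orbifold has negative Euler characteristic.

\begin{lemma}\label{lem:filling}
Let $L$ be a nontrivial knot and let $h\in\Gamma_L$ be represented by an essential simple curve on the boundary torus. Let $\Gamma_L\to Q$ be a homomorphism to a finite group, let $k$ be the order of the image of $h$, and put $\bar\Gamma=\Gamma_L/\ncl{h^k}$.
\begin{enumerate}
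\item A finite index subgroup of $\bar\Gamma$ is the fundamental group of a closed orientable 3-manifold.
\item Suppose that $h$ is not a Seifert fiber of the outer piece. If $k$ is sufficiently large in terms of $L$ and $h$, then every finite order element of $\bar\Gamma$ is a product of conjugates of powers of $h$.
\end{enumerate}
\end{lemma}

Since $\Gamma_L$ is residually finite and $h$ has infinite order, there are choices of $Q$ for which $k$ is arbitrarily large.

\begin{proof}
Let $\mathcal O$ be the orbifold obtained from the exterior of $L$ by Dehn filling along $h$ and giving the core the cone angle $2\pi/k$. Its orbifold fundamental group is $\bar\Gamma$. The homomorphism $\bar\Gamma\to Q$ is injective on the local group $\langle h\rangle\cong\Z/k$. So its kernel corresponds to a closed orientable manifold $N$ covering $\mathcal O$. This proves (1).

For (2), let $X$ be the outer piece and let $\widehat X\subset\mathcal O$ be its union with the filling. If $X$ is hyperbolic, then so is $\widehat X$ for large $k$, by Thurston's hyperbolic Dehn surgery theorem \cite{Thurston}. Suppose instead that $X$ is Seifert fibered over an orbifold $\Sigma$, and let $\Delta\geq1$ be the geometric intersection number of $h$ with the fiber. The fibration extends over $\widehat X$. The new base is obtained by capping a boundary circle of $\Sigma$ with a disk that has one cone point of order $k\Delta$. Its Euler characteristic $\chi(\Sigma)+1/(k\Delta)$ is negative for large $k$.

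In either case every component of the preimage of $\widehat X$ in $N$ is aspherical and has incompressible, possibly empty, boundary. The same holds for the preimages of the other JSJ pieces. Hence $N$ is aspherical.

The group $\bar\Gamma$ now acts on the contractible 3-manifold $\widetilde N$, and its nontrivial point stabilizers are the conjugates of $\langle h\rangle$. By Smith theory every element of prime power order has a fixed point, so it is conjugate to a power of $h$. Every element of finite order is a product of elements of prime power order.
\end{proof}

For a knot $J$ and an integer $e\geq1$, let $\nu_J(e)\in\Z/2$ be the parity of the multiplicity of a primitive $e$-th root of unity as a root of the Alexander polynomial $\Delta_J$. By the Fox--Milnor condition \cite{FM}, concordant knots have the same function $\nu$. The next lemma lets us compare cabling parameters. Hom and Park use Levine--Tristram signatures for the same purpose.

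\begin{lemma}\label{lem:parity}
Let $J=K_{p,q}$ with $q>0$.
\begin{enumerate}
\item If $e$ divides $p$, then $\nu_J(e)=0$.
\item If $b>1$ divides $q$, then $\nu_J(pb)=\nu_J(b)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a unit we have
\[ \Delta_J(t)=\Delta_K(t^p)\cdot\frac{(t^{pq}-1)(t-1)}{(t^p-1)(t^q-1)}. \]
The roots of the second factor are simple. They are the roots of unity whose order divides $pq$ but divides neither $p$ nor $q$. Since $\Delta_K(1)\neq0$, this gives (1).

If $\zeta$ has order $b$ or $pb$, then $\zeta^p$ has order $b$. So the first factor vanishes to the same order at $\zeta$ in both cases. The second factor vanishes only in the case of order $pb$. This gives (2).
\end{proof}

\section{Proofs of Theorem~\ref{thm:closed} and Corollary~\ref{cor:lens}}\label{sec:closed}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $M$ be the quotient of $H_1(W;\Z[1/\delta])$ by the submodule generated by the image of $T(Y_0)$. By Lemma~\ref{lem:handles}(2) it suffices to show that every finite order element $u\in\pi_1(Y_1)$ has trivial image in $M$.

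Suppose not. Since $M$ is a finitely generated $\Z[1/\delta]$-module, there is a homomorphism $M\to\Z/m$, with $m$ coprime to $\delta$, which is nonzero on the image of $u$. The resulting homomorphism $\pi_1(W)\to\Z/m$ vanishes on the finite order elements of $\pi_1(Y_0)$, but not on the image of $u$, which has finite order. By Lemmas~\ref{lem:handles}(1) and~\ref{lem:groups} this contradicts Theorem~\ref{thm:key}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lens}]
Let $W$ be a ribbon $\Q$-homology cobordism from $Y$ to $L(p,q)\#Z$. Lemma~\ref{lem:handles}(3) gives $\delta=1$ and $H_1(Y)\cong\Z/p$. By Theorem~\ref{thm:closed} we have $T(Y)=H_1(Y)$. Hence $Y=S\#Z'$, where $S$ is spherical with $H_1(S)\cong\Z/p$, and $Z'$ is an integral homology sphere.

Let $\widetilde W$ be the connected $p$-fold cyclic cover of $W$. The differential of its relative handle chain complex is a square matrix over $\Z[\Z/p]$ with augmentation $E$. It is invertible modulo $p$, because $\mathbb F_p[\Z/p]$ is a local ring. So $\widetilde W$ is a ribbon $\Q$-homology cobordism from $\widetilde S\#\,pZ'$ to $pZ$, where $pZ$ denotes the sum of $p$ copies of $Z$. By Lemma~\ref{lem:handles}(3) the spherical manifold $\widetilde S$ is an integral homology sphere, so it is $S^3$ or $\pm P$.

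For integral homology spheres the correction term $d$ of \cite{OS} is an even integer, additive, and invariant under $\Q$-homology cobordism. Hence $d(\widetilde S)=p\,(d(Z)-d(Z'))$ is divisible by $2p$. Since $|d(\pm P)|=2$, we get $\widetilde S=S^3$. Thus $S$ is a lens space of order $p$.

To identify $S$ we argue as in \cite{GL}. For every character $\chi$ of $H_1(W)\cong\Z/p$ we have just seen that $H_*(W,Y;\C_\chi)=0$. So all twisted signatures of $W$ vanish, and the two ends have the same Atiyah--Patodi--Singer invariants $\rho_\chi$ \cite{APS}. These are additive under connected sum and vanish on integral homology spheres. Therefore $S$ and $L(p,q)$ have the same invariants $\rho_\chi$. These determine an oriented lens space \cite[Section~7]{AB}.
\end{proof}

\section{Proof of Theorem~\ref{thm:cable}}\label{sec:cable}

\begin{proof}[Proof of Theorem~\ref{thm:cable}]
Let $J$ be a nontrivial knot with $J\leq K_{p,q}$. After taking mirror images we may assume that $q>0$. Let $\Gamma$ be the group of $J$, let $G$ be the fundamental group of the exterior of the ribbon concordance, and let $\phi\colon G\to\Z$ be the abelianization, sending a meridian to $1$. By Lemma~\ref{lem:handles}, $G$ is a balanced extension of $\Gamma$ of determinant $1$.

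Let $h\in\Gamma$ be the boundary curve of slope $pq$, so that $\phi(h)=pq$. The concordance identifies the meridians and longitudes at its two ends. So $h$ is freely homotopic in the concordance exterior to the curve of slope $pq$ for $K_{p,q}$. That curve is a parallel copy of $K_{p,q}$ on the boundary of the companion solid torus. It is therefore homotopic in the complement of $K_{p,q}$ to $p$ times the core of this solid torus. The core has linking number $q$ with $K_{p,q}$. We obtain an element $u\in G$ with
\[ u^p=h\qquad\text{and}\qquad\phi(u)=q. \]

Let $k$ be the order of $h$ in a finite quotient of $\Gamma$, to be chosen large. Put
\[ \bar\Gamma=\Gamma/\ncl{h^k},\qquad\bar G=G/\ncl{h^k}. \]
Then $\bar G$ is a balanced extension of $\bar\Gamma$ of determinant $1$, and $u$ has finite order in $\bar G$. By Lemmas~\ref{lem:filling}(1) and~\ref{lem:groups}, Theorem~\ref{thm:key} applies to $\bar\Gamma$. For every divisor $m$ of $pq$, the reduction of $\phi$ modulo $m$ is defined on $\bar G$. Hence:
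\begin{equation}\label{eq:divides}
\text{if $\phi \bmod m$ vanishes on all finite order elements of $\bar\Gamma$, then $m\mid q$.}
\end{equation}

First suppose that $h$ is not a Seifert fiber of the outer piece of $J$. For large $k$, Lemma~\ref{lem:filling}(2) shows that the hypothesis of \eqref{eq:divides} holds with $m=pq$. But $pq$ does not divide $q$. So $h$ is a fiber. Since $h$ is not the meridian, we conclude that
\[ J=L_{r,s}\quad\text{for some knot $L$, with $r\geq2$ and $rs=pq$.} \]
It remains to show that we can take $r=p$.

We claim that we can arrange that $p$ divides $r$. Suppose first that $L$ is nontrivial. Cutting the exterior of $J$ along the cabling annulus gives a solid torus and the exterior of $L$. Accordingly
\[ \Gamma=\langle v\rangle*_{\,v^r=h}\Gamma_L,\qquad\phi(v)=s, \]
where $h\in\Gamma_L$ is the boundary curve of slope $s/r$. This slope is neither integral nor meridional, so it is not a Seifert fiber of the outer piece of $L$. We choose $k$ so large that Lemma~\ref{lem:filling}(2) applies to $L$ and $h$, with the finite quotient of $\Gamma$ restricted to $\Gamma_L$. We have
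\[ \bar\Gamma=\langle v\mid v^{rk}\rangle*_{\langle h\rangle}\big(\Gamma_L/\ncl{h^k}\big), \]
and $h$ has order $k$ in both factors. A finite order element of an amalgam is conjugate into a factor. Since $\phi(v)$ and $\phi(h)$ are multiples of $s$, the hypothesis of \eqref{eq:divides} holds with $m=s$. So $s$ divides $q$, and therefore $p$ divides $r$.

Suppose next that $L$ is trivial, so that $J=T_{r,s}=T_{s,r}$ with $r,s\geq2$. Since $J$ is concordant to $K_{p,q}$, Lemma~\ref{lem:parity}(1) gives $\nu_J(p)=0$. As $p$ divides $rs$, the formula for the Alexander polynomial of $T_{r,s}$ shows that $p$ divides $r$ or $s$. After exchanging $r$ and $s$ if necessary, the claim holds in this case too.

Write $r=pb$, so that $q=bs$. Lemma~\ref{lem:parity}(1), applied to $J=L_{r,s}$, gives $\nu_J(pb)=\nu_J(b)=0$. If $b>1$, then Lemma~\ref{lem:parity}(2), applied to the concordant knot $K_{p,q}$, gives $\nu_J(pb)\neq\nu_J(b)$. Hence $b=1$ and $J=L_{p,q}$.
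\end{proof}

\section{Proof of Theorem~\ref{thm:key}}\label{sec:key}

Throughout this section $\Gamma$ satisfies the hypotheses of Theorem~\ref{thm:key}. We fix an epimorphism $F\to\Gamma$, where $F$ is free on generators $y_1,\dots,y_r$. Given a word $z\in F$ and a map $a\colon B\to U(N)^r$, we write $z(a)\colon B\to U(N)$ for the map obtained by substitution. All norms are operator norms.

For a prime power $M$ let $B_M=S^2\cup_Me^3$ be the Moore space, in which the 3-cell is attached with degree $M$. It is simply connected, and
\[ K_1(C(B_M))=K^1(B_M)\cong H^3(B_M)\cong\Z/M. \]

We use the following results about the reduced $C^*$-algebra $C^*_r\Gamma$. Here $X$ is a classifying space for proper actions of $\Gamma$, and $[g]\in K_1(C^*_r\Gamma)$ is the class of the unitary $g\in\Gamma$.
\begin{itemize}
\item[(A)] Since $\Gamma$ has the Haagerup property, the Baum--Connes assembly map $K^\Gamma_*(X)\to K_*(C^*_r\Gamma)$ is an isomorphism \cite{HK}.
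\item[(B)] For the same reason $C^*_r\Gamma$ satisfies the universal coefficient theorem \cite{Tu}. In particular, for every compact metrizable space $B$, every homomorphism $K_1(C^*_r\Gamma)\to K^1(B)$ is induced by a class in $KK(C^*_r\Gamma,C(B))$.
\item[(C)] There are natural maps $K_*(B\Gamma)\to K^\Gamma_*(X)\to K_*(X/\Gamma)$, whose composite is induced by the canonical map $B\Gamma\to X/\Gamma$. The class in $K_1(B\Gamma)$ of a loop representing $g$ is sent, by the first map followed by assembly, to $\pm[g]$. See \cite{MV, BMV}.
\end{itemize}

\begin{proposition}\label{prop:kk}
Let $m$ be a power of a prime $p$, and let $\phi\colon\Gamma\to\Z/m$ be a homomorphism that vanishes on all finite order elements. Let $g\in\Gamma$ satisfy $\phi(g)\neq0$. Then there are a power $M$ of $p$ and a class $\alpha\in KK(C^*_r\Gamma,C(B_M))$ with $\alpha_*[g]\neq0$.
\end{proposition}

\begin{proof}
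Since $\Gamma$ has finite virtual cohomological dimension, we can take $X$ to be a finite-dimensional $\Gamma$-CW complex \cite[Chapter~VIII]{Brown}. Its stabilizers are finite, so they lie in the kernel of $\phi$. Hence $X\times_\Gamma\Z/m\to X/\Gamma$ is a principal $\Z/m$-bundle. As $X$ is finite-dimensional, the bundle is classified by a map to a lens space $\Lambda=S^{2s+1}/(\Z/m)$ with $s\geq1$. By (A) and (C) we obtain a homomorphism
\[ K_1(C^*_r\Gamma)\cong K_1^\Gamma(X)\to K_1(X/\Gamma)\to K_1(\Lambda). \]
It sends $\pm[g]$ to the class of a loop representing $\phi(g)\in H_1(\Lambda)=\Z/m$.

The homology of $\Lambda$ vanishes in positive even degrees. So no differential in the Atiyah--Hirzebruch spectral sequence hits $H_1(\Lambda)$, and $H_1(\Lambda)\to K_1(\Lambda)$ is injective. The image of $[g]$ is thus a nonzero element of $p$-power order in a finitely generated abelian group. Some homomorphism $K_1(\Lambda)\to\Z/M$, with $M$ a power of $p$, is nonzero on it. Now apply (B) to the composite $K_1(C^*_r\Gamma)\to\Z/M\cong K^1(B_M)$.
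\end{proof}

The next step is the quasidiagonality argument of \cite{DE, Dadarlat}, which we give in the form that we need.

\begin{proposition}\label{prop:almost}
Let $B$ be a finite complex and let $\alpha\in KK(C^*_r\Gamma,C(B))$. Let $g\in F$, let $R$ be a finite subset of the kernel of $F\to\Gamma$, and let $\varepsilon>0$. Then there are $N\geq2$ and a continuous map $a\colon B\to U(N)^r$ such that
\begin{enumerate}
\item $\|z(a)-1\|<\varepsilon$ at every point of $B$, for all $z\in R$;
\item the class of $g(a)$ in $K^1(B)$ is $\alpha_*[g]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi$ be the direct sum of a sequence of finite-dimensional representations of $\Gamma$, in which the regular representation of every finite quotient occurs infinitely often. Let $H$ be its Hilbert space, and let $A$ be the $C^*$-algebra generated by $\pi(\Gamma)$. Then $A$ contains no nonzero compact operator. The trivial representation of $\Gamma$ defines a character $\chi\colon A\to\C$. By residual finiteness the regular representation of $\Gamma$ is weakly contained in $\pi$. This gives a homomorphism $A\to C^*_r\Gamma$, along which we pull back $\alpha$.

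Let $\mathcal L$ be the algebra of adjointable operators on the Hilbert module $H\otimes C(B)$, and let $\mathcal K=\mathcal K(H)\otimes C(B)$ be its ideal of compact operators. We regard $\pi$ as a unital homomorphism $A\to\mathcal L$. In the Cuntz picture \cite[Section~17.6]{Blackadar}, the class $\alpha$ is given by two $*$-homomorphisms $\tau_0,\tau_1\colon A\to\mathcal L$ that agree modulo $\mathcal K$. Put
\[ \sigma_i=\tau_i+\chi(\,\cdot\,)\big(1-\tau_i(1)\big),\qquad i=0,1. \]
These are unital $*$-homomorphisms that agree modulo $\mathcal K$, and
\[ \alpha_*[g]=[\sigma_0(g)\sigma_1(g)^*]\in K_1(\mathcal K)=K^1(B). \]

Since $C(B)$ is nuclear and $\pi$ is faithful modulo compact operators, Kasparov's version of Voiculescu's theorem \cite{Kasparov} applies. It gives a unitary $U$ such that $\sigma'=U(\pi\oplus\sigma_1)U^*$ agrees with $\pi$ modulo $\mathcal K$ and $\|\sigma'(g)-\pi(g)\|<1$. Put $\sigma=U(\pi\oplus\sigma_0)U^*$. Then $\sigma$ also agrees with $\pi$ modulo $\mathcal K$. In the factorization
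\[ \sigma(g)\pi(g)^*=\sigma(g)\sigma'(g)^*\cdot\sigma'(g)\pi(g)^* \]
the first factor represents $\alpha_*[g]$, and the second is within distance $1$ of the identity. Hence
\begin{equation}\label{eq:class}
[\sigma(g)\pi(g)^*]=\alpha_*[g].
\end{equation}

Let $P_j$ be the projection onto the first $j$ summands of $H$, and let $N_j$ be its rank. These projections commute with $\pi$ and form an approximate unit for $\mathcal K$. For $\gamma\in\Gamma$ put $v_j(\gamma)=P_j\sigma(\gamma)P_j\in M_{N_j}(C(B))$. Since $\sigma(\gamma)-\pi(\gamma)\in\mathcal K$, we have
\begin{equation}\label{eq:cut}
\big\|\sigma(\gamma)-v_j(\gamma)\oplus(1-P_j)\pi(\gamma)\big\|\to0\qquad\text{as }j\to\infty.
\end{equation}
As $\sigma$ and $\pi$ are unitary representations of $\Gamma$, the maps $v_j$ are asymptotically unitary and asymptotically multiplicative. For large $j$ let $a_j\colon B\to U(N_j)^r$ consist of the unitary parts of the polar decompositions of $v_j(y_1),\dots,v_j(y_r)$. Then $\|z(a_j)-v_j(z)\|\to0$ for every $z\in F$. This gives (1) for large $j$.

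By \eqref{eq:cut}, for large $j$ the unitary $\sigma(g)\pi(g)^*$ is close to $g(a_j)\,(P_j\pi(g)P_j)^*\oplus1$. The unitary matrix $P_j\pi(g)P_j$ is constant on $B$, so its class vanishes. Now (2) follows from \eqref{eq:class}.
\end{proof}

We now add parameters to the argument of Gerstenhaber and Rothaus.

\begin{proposition}\label{prop:degree}
Let $w_1,\dots,w_n\in F*F_n$ have exponent sum matrix $E$ with respect to $x_1,\dots,x_n$. Let $B$ be a connected finite complex of dimension $3$, let $a\colon B\to U(N)^r$ be continuous, and let $\varepsilon>0$. Put
\[ O=\big\{(b,x)\in B\times U(N)^n\ :\ \|w_i(a(b),x)-1\|<\varepsilon\text{ for all }i\big\}. \]
Then the kernel of the map $H^3(B)\to H^3(O)$ induced by the projection is annihilated by $(\det E)^N$.
\end{proposition}

\begin{proof}
Write $V=U(N)^n$, and define $w\colon B\times V\to V$ by $w(b,x)=(w_i(a(b),x))_i$. By \cite[Theorem~1]{GR}, each map $w(b,\cdot)\colon V\to V$ has degree $(\det E)^N$. Let $\theta$ be the orientation class in the top cohomology of $V$. It lifts to $H^*(V,V\setminus\{1\})$. So $w^*\theta$ lifts to $H^*(B\times V,O')$, where $O'$ is the complement of $w^{-1}(1)$.

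Suppose that $c\in H^3(B)$ pulls back to zero on $O$. Then $c\times1$ lifts to $H^3(B\times V,O)$. The open sets $O$ and $O'$ cover $B\times V$, so
\[ (c\times1)\cup w^*\theta=0. \]
Since $H^*(V)$ is free, we have $H^*(B\times V)=H^*(B)\otimes H^*(V)$. The component of $w^*\theta$ in $H^0(B)\otimes H^*(V)$ is $(\det E)^N(1\times\theta)$. All the other components have zero product with $c\times1$, because $B$ has dimension $3$. Hence $(\det E)^N\,c\times\theta=0$, and so $(\det E)^Nc=0$.
\end{proof}

Finally we recall two facts about $U(N)$ for $N\geq2$. Let $e$ be a generator of $H^3(U(N))\cong\Z$. First, $H^2(U(N))=0$, so $e$ is primitive. That is, $(ff')^*e=f^*e+f'^*e$ for any two maps $f,f'$ from a space to $U(N)$. Second, a map $f\colon B_M\to U(N)$ with $f^*e=0$ is null-homotopic. Indeed, $f$ lifts to the universal cover $SU(N)\times\mathbb R$. This space is 2-connected and $e$ pulls back to a generator of its third cohomology, so $f^*e$ is the only obstruction to a null-homotopy.

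\begin{proof}[Proof of Theorem~\ref{thm:key}]
We may assume that $m$ is a power of a prime $p$ not dividing $\delta$. We lift the relators $w_i$ to $F*F_n$. Suppose that a word $u\in F*F_n$ represents an element of finite order $k$ in $G$ with $\phi(u)\neq0$.

The rows of $E$ generate a subgroup of $\Z^n$ that contains $\delta\Z^n$. So there are a word $g\in F$ and integers $c_i$ such that
\begin{equation}\label{eq:abelian}
\delta\,[u]=[g]+\sum_ic_i[w_i]\qquad\text{in }H_1(F*F_n).
\end{equation}
In particular $\phi(g)=\delta\,\phi(u)\neq0$. Since $u^k$ is trivial in $G$, it is a product in $F*F_n$ of $\ell\geq1$ conjugates of elements of $\{w_1,\dots,w_n\}\cup R$ and their inverses, where $R$ is a finite subset of the kernel of $F\to\Gamma$. Put $\varepsilon=1/\ell$.

Apply Proposition~\ref{prop:kk} to the image of $g$ in $\Gamma$, and then apply Proposition~\ref{prop:almost}. We obtain a power $M$ of $p$ and a map $a\colon B_M\to U(N)^r$ such that $\|z(a)-1\|<\varepsilon$ for all $z\in R$, and such that $g(a)$ is not null-homotopic. Thus
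\[ c=g(a)^*e\ \in\ H^3(B_M)\cong\Z/M \]
is nonzero.

Let $O$ be the open set of Proposition~\ref{prop:degree}. Each word $z\in F*F_n$ defines a map $z\colon O\to U(N)$, and $z\mapsto z^*e$ is a homomorphism $F*F_n\to H^3(O)$. The unitary matrices that do not have a given number of modulus one as an eigenvalue form a contractible set. So $z^*e=0$ whenever some such number is not an eigenvalue of $z$ at any point of $O$.

On $O$ we have $\|w_i-1\|<1$, so $-1$ is never an eigenvalue of $w_i$, and $w_i^*e=0$. The distance from the identity is conjugation invariant and subadditive on $U(N)$, so on $O$ we also have
\[ \|u^k-1\|\leq\ell\varepsilon=1. \]
Hence $\exp(\pi i/k)$ is never an eigenvalue of $u$, and $u^*e=0$. By \eqref{eq:abelian} it follows that $g^*e=0$ in $H^3(O)$.

But $g^*e$ is the pullback of $c$. Proposition~\ref{prop:degree} therefore gives $\delta^Nc=0$. Since $M$ is a power of $p$ and $p$ does not divide $\delta$, we get $c=0$, a contradiction.
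\end{proof}

\end{document}
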